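\documentclass[12pt]{amsart}
\usepackage{amsmath, amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\KL}{\operatorname{KL}}
\newcommand{\lam}{\lambda}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}

\begin{document}

\title{Binary trees and the propinquity of divisors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, for every $k$, the exponent $\alpha_k$ which measures how close
together $k$ divisors of a typical integer can be. It follows that $\alpha_k$
is strictly decreasing, as Tenenbaum conjectured, and that
$\alpha_k\asymp k^{-s}$ for a constant $s$.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

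Given $k\ge2$, let $\alpha_k$ be the supremum of the real numbers $a$ for which
almost all positive integers $n$, in the sense of natural density, have divisors
satisfying
$$
d_1<d_2<\cdots<d_k\le d_1\bigl(1+(\log n)^{-a}\bigr).
$$
In this paper we determine $\alpha_k$ for every $k$.

The spacing of the divisors of $n$ is controlled by the growth of its prime
factors $p_1<p_2<\cdots$. Ford \cite{Smir} counted the integers for which
$\log\log p_j$ stays on one side of a line, a condition which arises when one
seeks a divisor in a prescribed interval \cite{Ford}. For a typical $n$ we have
$\log\log p_j\sim j$, so there are about $(\log n)^{\log3}$ distinct ratios of
divisors, with logarithms in $[-\log n,\log n]$. This suggests that
$$
\alpha_2=g:=\log3-1,
$$
as was conjectured by Erd\H os \cite{Er} and proved by Erd\H os and Hall
\cite{EH} (upper bound) and Maier and Tenenbaum \cite{MT84} (lower bound).
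For $k\ge3$, Maier and Tenenbaum \cite{MT09} gave lower bounds and the upper
bound $\alpha_k\le(\log2)/(k+1)$. Tenenbaum \cite{Ten} conjectured that the
sequence $(\alpha_k)$ is strictly decreasing; see also \cite[\S1.3]{FGK}.

Ford, Green and Koukoulopoulos \cite{FGK} model the logarithms of the prime
factors by a random set $\mathbf A$ which contains each positive integer $i$
independently with probability $1/i$. Let $\beta_k$ be the supremum of the $c<1$
such that, with probability tending to 1 as $D\to\infty$, the set
$\mathbf A\cap[D^c,D]$ has $k$ distinct subsets with equal sums. Problem 1 of
\cite{FGK} is to determine $\beta_k$. One has
\be\label{alphabeta}
\alpha_k=\frac{\beta_k}{1-\beta_k}.
\ee
Here the lower bound for $\alpha_k$ is \cite[Theorem 6]{FGK}, and the upper bound
was proved recently by Mao and Song \cite[Theorem 1.2]{MS} and by Hou and Zhao
\cite{HZ}.

The number $\beta_k$ solves an optimization problem. A \emph{system} consists of
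\begin{itemize}
\item spaces $\Q\one=V_0<V_1<\cdots<V_m\le\Q^k$, each spanned by vectors in
$\{0,1\}^k$, with $V_m$ contained in no hyperplane $x_i=x_j$ ($i\ne j$);
\item numbers $1\ge c_1\ge\cdots\ge c_{m+1}\ge0$;
\item probability measures $\mu_j$ on $V_j\cap\{0,1\}^k$, for $1\le j\le m$.
\end{itemize}
A \emph{subflag} $V'$ is a sequence of spaces $\Q\one\le V_1'\le\cdots\le V_m'$
with $V_j'\le V_j$. It is proper if some $V_j'\ne V_j$. Let $H_\mu(X)$ be the
entropy of the distribution induced by $\mu$ on the cosets of $X$, and put
$$
\Phi(V')=\sum_{j=1}^m(c_j-c_{j+1})\bigl(H_{\mu_j}(V_j')-\dim V_j/V_j'\bigr)
-c_{m+1}\dim V_m/V_m'.
$$
After summation by parts, this is the difference of the e-values of $V'$ and $V$
in \cite{FGK}. Let $\gamma_k$ be the supremum of $c_{m+1}$ over the systems with
$\Phi\ge0$ on all subflags. Let $\tilde\gamma_k$ be the supremum over those with
$\Phi>0$ on all proper subflags. By \cite[Theorem 7]{FGK}, with the local
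corrections to its proof given in \cite{MS},
\be\label{sandwich}
\tilde\gamma_k\le\beta_k\le\gamma_k.
\ee
In fact equality holds throughout \cite{HZ,MS}. Particular systems were used in
\cite{FGK} to bound $\beta_{2^r}$ from below, and values of $\beta_3$ and
$\beta_4$ were announced there without proof. We know of no earlier proof of an
exact value with $k\ge3$.

Heuristically, one reads the prime factors of $n$ from the largest to the
smallest. The $k$ divisors agree at first and then separate in stages, along a
binary tree. Each separation imposes a linear condition on the logarithms of the
primes. The difficulty is that one condition may serve several branches at once,
and the systems above allow all such coincidences. We shall see that they
never help, and that the optimum for a tree is given by a recursion.

By a \emph{tree} we mean a finite rooted tree in which each vertex is either a
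\emph{leaf} or a \emph{node} with two children. We identify a tree with its set
of nodes, and write $o$ for the root and $p(v)$ for the parent of $v$.
Positive weights $w_v$ on the nodes are \emph{admissible} if
$w_v\ge\frac52w_{p(v)}$ for $v\ne o$. Put $w(T)=\sum_{v\in T}w_v$.

For a tree $T$ with admissible weights and a set $S$ of its leaves, define
$F(T,S)$ as follows. If $T$ has no node, then $F(T,S)=0$. Otherwise let $v$ be a
heaviest node, ties being broken by a fixed ordering. Its children $a,b$ are
leaves. Remove them, so that $v$ becomes a leaf of a tree $T'$, and let
$S'=S\setminus\{a,b\}$. Then
\be\label{rec}
F(T,S)=\begin{cases}
F(T',S') & \text{if } a,b\notin S,\\
F(T',S')+w_v\log2 & \text{if } |S\cap\{a,b\}|=1,\\
w_v\log\bigl(e^{F(T',S'\cup\{v\})/w_v}+2e^{F(T',S')/w_v}\bigr)
& \text{if } a,b\in S.
\end{cases}
\ee
Let $F(T)$ be the value when $S$ is the set of all leaves, which does not depend
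on how ties are broken (Lemma \ref{gibbs}). Put
$$
G(T)=F(T)-w(T).
$$
A single node of weight 1 has $G=g$.

A \emph{ranking} of a tree with $k$ leaves is an ordering $v_1,\ldots,v_{k-1}$
of its nodes in which parents precede their children. By Lemma \ref{marginal}
there are unique admissible weights such that
\be\label{canonical}
G(\{v_1,\ldots,v_j\})=g\qquad(1\le j\le k-1).
\ee
They are found one at a time, starting with $w_{v_1}=1$, and we call them
\emph{canonical}. Let $W_k$ be the least total canonical weight of a ranked tree
with $k$ leaves.

\begin{thm}\label{main}
For every $k\ge2$,
$$
\alpha_k=\frac{\log3-1}{W_k},\qquad \beta_k=\frac{\log3-1}{\log3-1+W_k}.
$$
\end{thm}

\begin{thm}\label{order}
For every $k\ge2$,
\be\label{steps}
\Bigl(1+\frac{10}k\Bigr)^{-1}\alpha_k\le\alpha_{k+1}<\Bigl(1-\frac1k\Bigr)\alpha_k.
\ee
Moreover, there is a constant $s$ with $2.41<s<2.84$ such that
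$\alpha_k\asymp k^{-s}$ for $k\ge2$.
\end{thm}

{\bf Remarks.} Put $\vartheta=\log\frac2{e-1}$. If $v_j$ is the heaviest of
$v_1,\ldots,v_j$, then \eqref{canonical} says that $w_{v_j}=D/\vartheta$, where
$D$ is the decrease in $F(\{v_1,\ldots,v_{j-1}\},S)$ when $v_j$ is removed from
the set $S$ of all leaves. Thus $W_3=1+\vartheta^{-1}\log\frac32$. For $k=4$
there are two ranked trees up to symmetry. Their weights, rounded, are
$(1,2.6707,3.8445)$ and $(1,2.6707,8.0684)$. For $k=5$ there are five. Two of
them have weights $(1,2.6707,3.8445,8.5218)$ and $(1,2.6707,8.0684,4.2988)$,
with totals $16.0369$ and $16.0378$, and the other totals exceed 17. Hence
$$
\alpha_3=0.026865\ldots,\qquad\alpha_4=0.013121\ldots,\qquad
\alpha_5=0.006149\ldots.
$$
The corresponding $\beta_3$ and $\beta_4$ are the values announced in \cite{FGK}.

The number $1/s$ is the common value of the exponents $\zeta_\pm$ of \cite{FGK},
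where it is shown to be a lower bound for the exponent of $\log\log n$ in the
normal size of the Erd\H os--Hooley function. Our theorems give
$s=\log W_k/\log k+O(1/\log k)$, but no closed formula for $s$. All our results
on $\beta_k$ rest on \eqref{sandwich} alone, and \eqref{alphabeta} serves only
to pass to $\alpha_k$.

\begin{cor}[Tenenbaum's conjecture]\label{cor}
We have $\alpha_2>\alpha_3>\alpha_4>\cdots$.
\end{cor}

\emph{Proof of Corollary \ref{cor}.} Delete the last node from a ranked tree with
$k+1$ leaves. By \eqref{canonical}, what remains is a ranked tree with $k$ leaves
and its canonical weights. Hence $W_k<W_{k+1}$, and Theorem \ref{main} applies.
\qed

\medskip
The recursion \eqref{rec} and the measures attached to it are modelled on the
$\rho$-equations and optimal measures of \cite{FGK}, where they are worked out
for complete binary trees split one whole level at a time. Two further
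ingredients are needed here. The first is an entropy inequality (Lemma
\ref{decouple}) which bounds an arbitrary system by a tree. The second is the
strict submodularity of $G$ (Lemma \ref{submod}), which allows us to construct an
optimal system by linear programming duality. The positivity of coefficients in
the proof of Lemma \ref{submod} is akin to the alternating-sign property of the
hard-core lattice gas \cite{SS}.

\section{Entropy on weighted trees}\label{sec:trees}

Let $T$ be a tree with admissible weights. For a vertex $v$, let $T_v$ be the set
of nodes, and $B_v$ the set of leaves, at or below $v$. An \emph{initial subtree}
is a nonempty set of nodes closed under taking parents. It is a tree in its own
right, some of whose leaves may be nodes of $T$. List the nodes as
$u_1\prec\cdots\prec u_n$ in order of nondecreasing weight, and put
$U_j=\{u_1,\ldots,u_j\}$.

For $0\le r\le\frac25w_o\log2$, define $F_r(T,S)$ and $F_r(T)$ by \eqref{rec},
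but give the tree without nodes the value $r$ when its leaf belongs to $S$, and
$0$ otherwise. Thus $F=F_0$. The right side of \eqref{rec} is nondecreasing in
the values of $F$ on $T'$, and adding a constant to these values adds the same
constant to it. We refer to these two facts as \emph{monotonicity}.

\begin{lem}\label{increment}
If $u$ is a leaf with parent $p$, and $u\notin S$, then
$$
w_p\log\tfrac32\le F_r(T,S\cup\{u\})-F_r(T,S)\le w_p\log2.
$$
\end{lem}

\begin{proof}
We use induction on $T$. Let $v$ be the node removed in \eqref{rec}. If $p\ne v$,
the bounds pass from $T'$ to $T$ by monotonicity. If $p=v$, the difference is
$w_v\log2$ or $w_v\log(1+\frac12e^{D/w_v})$, where
$D=F_r(T',S'\cup\{v\})-F_r(T',S')$. By induction, or because $D=r$ when $v=o$,
\be\label{Drange}
0\le D\le\tfrac25w_v\log2,
\ee
and the bounds follow.
\end{proof}

Draw $T$ in the plane. For a vector $x$ indexed by the leaves and a node $v$ with
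children $a,b$, let $\lam_v(x)$ be the coordinate of $x$ at the leftmost leaf of
$B_a$ minus its coordinate at the leftmost leaf of $B_b$. The $\lam_v$ are
coordinates on the space of such vectors modulo constants. If $\omega$ is a
$0$--$1$ vector, we call $\lam=(\lam_v(\omega))_{v\in T}$ its \emph{shape}, and
write $\lam^v$ for the part indexed by $T_v$. The vertex $v$ is \emph{free} if
$\lam^v=0$, that is, if $\omega$ is constant on $B_v$. The leaves of $T$ are
always free. If $v$ is not free, then $\lam^v$ determines $\omega$ on $B_v$.

For a random shape $\lam$, let $H$ denote Shannon entropy and put
$$
\HH_w(\lam)=\int_0^\infty H(\lam_v:w_v>\theta)\,d\theta,\qquad
\eta_v=H(\lam_v\mid\lam_u:u\succ v).
$$
Every set $C$ of nodes satisfies $H(\lam_v:v\in C)\ge\sum_{v\in C}\eta_v$, by the
chain rule, with equality if $C$ is a final segment for $\prec$. Hence, as in the
greedy algorithm of Edmonds \cite{Ed}, for any positive weights $w'$ we have
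\be\label{greedy}
\HH_{w'}(\lam)\ge\sum_{v\in T}w_v'\eta_v,\qquad\text{with equality if }w'=w.
\ee
We write $\KL$ for relative entropy.

\begin{lem}\label{gibbs}
There is a probability measure $\pi=\pi(T,r)$, positive on every shape, with the
following properties.
\begin{enumerate}
\item[(i)] If a random shape $\lam$ has law $\mu$, then
$$
\HH_w(\lam)+r\,\PP(\lam=0)\le F_r(T)-w_o\KL(\mu\|\pi),
$$
with equality when $\mu=\pi$.
\item[(ii)] Under $\pi$, we have $\eta_v>1$ if both children of $v$ are leaves,
and $0<\eta_v<1$ otherwise.
\item[(iii)] Under $\pi$, a nonzero linear form in $\lam$ vanishes with
probability at most $0.7$.
\end{enumerate}
\end{lem}

\begin{proof}
Reveal $\lam_{u_n},\ldots,\lam_{u_1}$ in this order. Just before $\lam_{u_j}$ is
revealed, we know the set $S_j$ of free leaves of $U_j$. If neither child of
$u_j$ is free, there is one possible value of $\lam_{u_j}$. If exactly one is
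free, there are two. In both cases $u_j$ is not free. If both children are free,
the possible values are $0,\pm1$, and $u_j$ is free just when the value is $0$.
Every sequence of possible values is a shape. By \eqref{rec}, we may define $\pi$
by giving each possible value the conditional probability
$$
\pi_j=\exp\Bigl(\frac{F_r(U_{j-1},S_{j-1})-F_r(U_j,S_j)}{w_{u_j}}\Bigr).
$$
For every shape, $-\sum_jw_{u_j}\log\pi_j=F_r(T)-r1_{\lam=0}$. Take expectations
under $\mu$. We have $\EE(-\log\pi_j)=\eta_{u_j}+\delta_j$, where $\delta_j\ge0$
is a conditional relative entropy and $\sum_j\delta_j=\KL(\mu\|\pi)$. Since
$w_{u_j}\ge w_o$, (i) follows from \eqref{greedy}.

Under $\pi$, the two values in the case of one free child are equally likely.
When both children of $v$ are free, the values $0,1,-1$ have probabilities
$q,\frac{1-q}2,\frac{1-q}2$, where by \eqref{Drange}
$$
q=\frac{e^{D/w_v}}{2+e^{D/w_v}}\in\Bigl[\frac13,\frac25\Bigr].
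$$
This distribution has entropy greater than $1.08$. A child which is a node is
free with probability at most $\frac25$, and if $v$ has such a child then
$\eta_v\le\log2+\frac25\log\frac32<1$. Also $\eta_v>0$, as $\pi(0)>0$.
This proves (ii).

For (iii), write the form as $\sum_i\ell_i\omega_i$, with coefficients not all
zero, and put $\ell_u=\sum_{i\in B_u}\ell_i$. Call a leaf $u$ of $U_j$
\emph{active} if it is free and $\ell_u\ne0$. Given what has been revealed, the
form equals a known number plus $\sum\ell_u\omega_u$, where the sum is over active
leaves and $\omega_u$ is the value of $\omega$ on $B_u$. Stop at the first stage
at which all active leaves are children of the next node $u_j$. This occurs at
the latest when $j=1$. There is then at least one active leaf, because there is
one initially and each earlier step preserved one.

If only one child of $u_j$ is free, then it is active, and the form takes two
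values with equal conditional probabilities. Suppose that both children $a,b$ are
free. If $\ell_a\ne\ell_b$, the outcomes $\lam_{u_j}=\pm1$ give different values,
so the form vanishes with conditional probability at most
$1-\frac{1-q}2\le0.7$. If $\ell_a=\ell_b\ne0$, the value taken when
$\lam_{u_j}\ne0$ is never taken when $\lam_{u_j}=0$, and we have the bound
$\max(q,1-q)\le\frac23$.
\end{proof}

By (i), $F_r(T)$ is the maximum of $\HH_w(\lam)+r\,\PP(\lam=0)$. In particular it
is continuous in the weights, nondecreasing in $r$, and independent of the
treatment of ties. For a node $v$ with children $a,b$, put
$$
\kappa_v(r)=w_v\log\frac4{2+e^{r/w_v}}\le w_v\log\frac43.
$$
Counting the possible values of $\lam_v$ as above, we find that any random shape
satisfies
\begin{multline}\label{root}
w_vH(\lam_v\mid\lam^a,\lam^b)+r\,\PP(\lam^v=0)\\
\le\bigl(\PP(\lam^a=0)+\PP(\lam^b=0)\bigr)w_v\log2
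-\kappa_v(r)\,\PP(\lam^a=0,\lam^b=0).
\end{multline}
Whatever the joint law of $\lam^a$ and $\lam^b$, equality holds for a suitable
conditional law of $\lam_v$. Take $\lam^a,\lam^b$ to be independent, with
arbitrary laws, and let them vanish with probabilities $y_a,y_b$. Then Lemma
\ref{gibbs} (i) gives
\be\label{product}
F_r(T_v)\ge\HH_w(\lam^a)+\HH_w(\lam^b)+(y_a+y_b)w_v\log2-\kappa_v(r)y_ay_b.
\ee

\begin{lem}\label{marginal}
Let $v$ be a leaf of $T$ with parent $p$, and make $v$ into a node of weight
$x\ge\frac52w_p$. Then $G(T\cup\{v\})-G(T)$ is a continuous, strictly increasing
function of $x$. It is negative for $x\le2.67w_p$ and positive for $x\ge4.57w_p$.
\end{lem}

\begin{proof}
Let $\lam$ have the law $\pi(T\cup\{v\},0)$. By \eqref{greedy} and Lemma
\ref{gibbs}, increasing $x$ by $\delta$ increases $F(T\cup\{v\})$ by at least
$\delta\eta_v>\delta$. So the function is strictly increasing.

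Run the recursion \eqref{rec} for $T\cup\{v\}$ and for $T$ in parallel, until $v$
is about to be removed from the former. Corresponding values of $F$ then differ
by $x\log(1+2e^{-D/x})$, where $w_p\log\frac32\le D\le w_p\log2$ by Lemma
\ref{increment}. By monotonicity, $G(T\cup\{v\})-G(T)$ lies between the values of
$x\log(1+2e^{-D/x})-x$ at these two extremes. This expression has the sign of
$x-D/\vartheta$. Finally, $\vartheta^{-1}\log\frac32>2.67$ and
$\vartheta^{-1}\log2<4.57$.
\end{proof}

Thus canonical weights exist, are unique, and satisfy
\be\label{ratio}
2.67\,w_{p(v)}<w_v<4.57\,w_{p(v)}\qquad(v\ne o).
\ee

For the rest of the paper, put $r_u=w_{p(u)}\log2$ for each vertex $u\ne o$, and
$r_o=0$.

\begin{lem}\label{submod}
If $A,B$ are initial subtrees of $T$, neither containing the other, then
$$
G(A)+G(B)>G(A\cup B)+G(A\cap B).
$$
\end{lem}

\begin{proof}
For each node $v$, let $\kappa_v=\kappa_v(r_v)>0$ and
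$q_v=e^{r_v/w_v}/(2+e^{r_v/w_v})$. Put $L(A,S)=\sum_{u\in S}r_u-F(A,S)$. In the
first two cases of \eqref{rec} we have $L(A,S)=L(A',S')$, and in the third
\be\label{Lrec}
L(A,S)=\kappa_v-w_v\log\Bigl(q_ve^{-L(A',S'\cup\{v\})/w_v}
+(1-q_v)e^{-L(A',S')/w_v}\Bigr).
\ee
Introduce variables $\xi_u\in\{0,1\}$ and parameters $t_u\in[0,1]$ for $u\in T$.
Define
$$
M_y=\prod_{u\in T_y\setminus\{y\}}\xi_u,\qquad
f_y=\sum_{z\in T_y}\kappa_zM_z,
$$
and, for a function $f$ of the $\xi_u$,
$$
\cE_uf=-w_u\log\Bigl(t_ue^{-f|_{\xi_u=1}/w_u}+(1-t_u)e^{-f|_{\xi_u=0}/w_u}\Bigr).
$$
Write $\cE^j=\cE_{u_j}\cdots\cE_{u_1}$ and $\Lambda(t)=\cE^nf_o$.

Suppose that $t_u=q_u$ for all $u$. By \eqref{Lrec} and induction on $j$,
$$
\cE^j\sum_{z\in U_j}\kappa_zM_z=L(U_j,S),
$$
where $S$ consists of the leaves $u$ of $U_j$ such that $\xi=1$ throughout $T_u$.
Indeed, $M_{u_j}$ involves none of $\xi_{u_1},\ldots,\xi_{u_j}$, and it equals 1
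just when both children of $u_j$ lie in $S$. For an initial subtree $A$, let
$t^A_u=q_u$ for $u\in A$ and $t_u^A=1$ otherwise. When $t_u=1$, the operator
$\cE_u$ simply sets $\xi_u=1$. So the same argument, applied to $A$, gives
\be\label{GLambda}
G(A)=\sum_{v\in A}(2w_v\log2-w_v-r_v)+\sum_{v\notin A}\kappa_v-\Lambda(t^A).
\ee

Call a function of $t$ \emph{positive} if it is a power series with nonnegative
coefficients converging on $[0,1]^T$. Let $\Lambda_{y,j}$ be the value of
$\cE^jf_y$ when all remaining variables equal 1. We show that every
$\Lambda_{y,j}$ is positive, by induction on $y$ from the leaves (where it is 0)
upwards.

Let $y$ have children $a,b$, so that $\sigma_j=\Lambda_{a,j}+\Lambda_{b,j}$ is
positive. We have $f_y=f_a+f_b+\kappa_yM_y$. Here $f_a$ and $f_b$ involve
disjoint sets of variables, all of which occur in $M_y$. By induction on $j$,
$$
\cE^jf_y=\cE^jf_a+\cE^jf_b+K_jM_{y,j},
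$$
where $M_{y,j}$ is $M_y$ with $\xi_{u_1},\ldots,\xi_{u_j}$ omitted, and
$K_j\ge0$ depends only on $t$. Put
$$
N_j(x)=e^{-\sigma_j/x}\bigl(1-e^{-K_j/x}\bigr).
$$
For each $x>0$, $N_0(x)$ is a positive constant. If $\xi_{u_j}$ does not occur in
$M_y$, then $N_j=N_{j-1}$. If it does, we subtract the formula defining
$\exp(-(\sigma_j+K_j)/w_{u_j})$ from that defining $\exp(-\sigma_j/w_{u_j})$.
The terms with $\xi_{u_j}=0$ cancel, leaving
$$
N_j(w_{u_j})=t_{u_j}N_{j-1}(w_{u_j}).
$$
For $0<\rho\le1$ we have $1-(1-z)^\rho=\sum_{i\ge1}b_iz^i$ with $b_i\ge0$ and
$b_1=\rho$. Since $0\le N_j(x)e^{\sigma_j/x}<1$, it follows that
$$
N_j(x/\rho)=\sum_{i\ge1}b_iN_j(x)^ie^{(i-\rho)\sigma_j/x}.
$$
The weights $w_{u_j}$ are nondecreasing, so these formulas show inductively that
$N_j(w_{u_j})$ is positive. They also show that it contains, with nonzero
coefficient, the product of the $t_u$ over $u\in U_j\cap T_y\setminus\{y\}$.
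Both properties pass to
$$
\Lambda_{y,j}=\sigma_j+K_j=\sigma_j-x\log\bigl(1-N_j(x)e^{\sigma_j/x}\bigr),
\qquad x=w_{u_j}.
$$
In particular, $\Lambda$ is positive and contains the monomial
$\prod_{u\ne o}t_u$.

For a monomial $P=\prod t_u^{e_u}$, the quantity
$P(t^{A\cup B})+P(t^{A\cap B})-P(t^A)-P(t^B)$ equals
$$
P(t^{A\cap B})\Bigl(1-\prod_{u\in A\setminus B}q_u^{e_u}\Bigr)
\Bigl(1-\prod_{u\in B\setminus A}q_u^{e_u}\Bigr).
$$
This is nonnegative, and it is nonzero for $P=\prod_{u\ne o}t_u$. The lemma now
follows from \eqref{GLambda}.
\end{proof}

\section{Proof of Theorem \ref{main} upper bound}\label{sec:upper}

Let $T$ be a tree with admissible weights, and let $V$ be a space of rational
vectors indexed by its leaves, with $\one\in V$. For $\theta\ge0$ and a vertex
$v$, put
$$
X_v(\theta)=\{x\in V:\lam_u(x)=0\text{ for all }u\in T_v\text{ with }w_u>\theta\}.
$$
For a node $v$ with children $a,b$, put $Y_v(\theta)=X_a(\theta)+X_b(\theta)$.
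The quotient $V/Y_v(\theta)$ records the linear conditions common to the two
branches at $v$. For a function $h$ on subspaces of $V$ with $h(V)=0$, define
$$
\Psi_v[h]=\int_0^\infty\Bigl(h(X_v(\theta))+\sum_{u\in T_v}h(Y_u(\theta))\Bigr)\,d\theta.
$$

\begin{lem}\label{decouple}
Suppose that for every node $v$, with children $a,b$, some vector of $V$ is
constant on $B_a$ and on $B_b$ and takes different values on them. Then
$\Psi_o[d]=w(T)$, where $d(X)=\dim V/X$. For every probability measure $\mu$ on
the $0$--$1$ vectors of $V$, we have $\Psi_o[H_\mu]\le F(T)$.
\end{lem}

\begin{proof}
Let $v$ have children $a,b$. For $\theta\ge w_v$ we have $X_v=X_a\cap X_b$. For
$\theta<w_v$, the space $X_v$ is cut out of $X_a\cap X_b$ by the equation
$\lam_v=0$, which is nontrivial by hypothesis. Since
$d(X_a\cap X_b)+d(X_a+X_b)=d(X_a)+d(X_b)$, we obtain
$\Psi_v[d]=\Psi_a[d]+\Psi_b[d]+w_v$. This proves the first assertion.

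Now let $\omega$ have law $\mu$ and shape $\lam$. Write $\Psi_v=\Psi_v[H_\mu]$ and
$x_v=\PP(\lam^v=0)$. The same reasoning gives
$$
\Psi_v=\Psi_a+\Psi_b+w_vH(\lam_v\mid\lam^a,\lam^b)-\int_0^\infty I(\theta)\,d\theta,
$$
where $I=H_\mu(X_a)+H_\mu(X_b)-H_\mu(X_a\cap X_b)-H_\mu(X_a+X_b)$. This is the
mutual information of $\omega+X_a$ and $\omega+X_b$ conditional on $\omega+Y_v$,
so $I\ge0$. Put $\kappa=\kappa_v(r_v)$. By \eqref{root},
\begin{multline}\label{step}
\Psi_v+r_vx_v\le(\Psi_a+r_ax_a)+(\Psi_b+r_bx_b)\\
-\kappa\,\PP(\lam^a=0,\lam^b=0)-\int_0^\infty I(\theta)\,d\theta.
\end{multline}

Call a node $u$ \emph{dependent} if $Y_u(0)\ne V$. If $T_v$ has no dependent node,
then $Y_u(\theta)=V$ for all $u\in T_v$ and all $\theta$, so
$\Psi_v=\HH_w(\lam^v)$. Put $r_v'=w_{p(v)}\log\frac32$ for $v\ne o$, and $r_o'=0$.
We claim that if $T_v$ does have a dependent node, then
\be\label{claim}
\Psi_v+r_vx_v\le F_{r_v'}(T_v).
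\ee
In either case we shall then have $\Psi_v+r_vx_v\le F_{r_v}(T_v)$, by Lemma
\ref{gibbs} (i) or by \eqref{claim}. At $v=o$ this is the second assertion.
We prove \eqref{claim} by induction from the leaves upwards.

First suppose that one of the two branches, say $T_a$, has a dependent node. By
\eqref{step} and induction, the left side of \eqref{claim} is at most
$F_{r_a'}(T_a)+F_{r_b}(T_b)$. Apply \eqref{product} with $r=r_v'$ to the laws
$\pi(T_a,r_a')$ and $\pi(T_b,r_b)$. Since
$$
(y_a+y_b)w_v\log2-\kappa_v(r_v')y_ay_b\ge r_a'y_a+r_by_b,
$$
we get $F_{r_v'}(T_v)\ge F_{r_a'}(T_a)+F_{r_b}(T_b)$, as required.

Now suppose that $v$ is the only dependent node of $T_v$. Then $a$ and $b$ are
nodes. Put
$$
M=\tfrac52w_v,\quad Y=Y_v(0),\quad Z=\omega+Y,\quad
F^*=F_{r_a}(T_a)+F_{r_b}(T_b),
$$
and let $\pi_a=\pi(T_a,r_a)$ and $\pi_b=\pi(T_b,r_b)$. All weights in $T_a$ and
$T_b$ are at least $M$. So for $\theta<M$,
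$$
I(\theta)=H(\lam^a)+H(\lam^b)-H(\lam^a,\lam^b)-H(Z).
$$
Also, by Lemma \ref{gibbs} (i),
$$
\Psi_a+r_ax_a\le F_{r_a}(T_a)+M\bigl(H(\lam^a)+\EE\log\pi_a(\lam^a)\bigr),
$$
and similarly for $b$. Let $R$ be the measure $\pi_a\times\pi_b$ with its mass at
$(0,0)$ multiplied by $e^{-\kappa/M}$. Then \eqref{step} gives
\be\label{step2}
\Psi_v+r_vx_v\le F^*+M\bigl(H(\lam^a,\lam^b)+H(Z)+\EE\log R(\lam^a,\lam^b)\bigr).
\ee

Since $Y$ contains $X_a(0)$ and $X_b(0)$, there are linear maps $\phi_a,\phi_b$
from $\Q^{T_a},\Q^{T_b}$ to $V/Y$ such that
$\phi_a(\lam^a(x))=\phi_b(\lam^b(x))=x+Y$ for all $x\in V$. They are nonzero
because $Y\ne V$. Let $P_z=\pi_a(\phi_a=z)$ and $P_z'=\pi_b(\phi_b=z)$. By Lemma
\ref{gibbs} (iii), $P_0,P_0'\le0.7$. The $R$-measure of the set where
$\phi_a=\phi_b=z$ is
$$
R_z=P_zP_z'-\varepsilon1_{z=0},\qquad
\varepsilon=\pi_a(0)\pi_b(0)\bigl(1-e^{-\kappa/M}\bigr).
$$
Apply Jensen's inequality, first conditionally on $Z$ and then to $Z$. The
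expression multiplying $M$ in \eqref{step2} is at most
$$
2H(Z)+\EE\log R_Z\le2\log\sum_z\sqrt{R_z}.
$$
By concavity of the square root and the Cauchy--Schwarz inequality,
$$
\sum_z\sqrt{R_z}\le\sum_z\sqrt{P_zP_z'}-\frac{\varepsilon}{2\sqrt{P_0P_0'}}
\le1-\frac\varepsilon{1.4}.
$$
Hence $\Psi_v+r_vx_v\le F^*-M\varepsilon/0.7$. On the other hand, \eqref{product}
applied to $\pi_a$ and $\pi_b$ gives
$$
F_{r_v'}(T_v)\ge F^*-\kappa'\pi_a(0)\pi_b(0),\qquad\kappa'=\kappa_v(r_v').
$$
So it is enough to show that
\be\label{numeric}
0.7\,\kappa'\le M\bigl(1-e^{-\kappa/M}\bigr).
\ee
Scale the weights so that $w_v=1$. Then $0\le r_v\le\frac25\log2$, whence
$0.186<\kappa<0.288$. The derivative of $\log(2+e^r)$ is at most $\frac25$ on this
range of $r$, so
$$
\kappa'-\kappa\le\tfrac25(r_v-r_v')\le\tfrac4{25}\log\tfrac43<\tfrac14\kappa.
$$
The left side of \eqref{numeric} is therefore below $0.875\kappa$. The right side
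is at least $\kappa(1-\kappa/5)>0.94\kappa$. This proves \eqref{claim}.
\end{proof}

Consider now a system with $\Phi\ge0$ on all subflags. Choose vectors
$\omega^1,\omega^2,\ldots\in\{0,1\}^k$ so that $\one,\omega^1,\omega^2,\ldots$ is
a basis of $V_m$ and each $V_j$ is spanned by an initial segment of it. Partition
$\{1,\ldots,k\}$ according to the values of $\omega^1,\ldots,\omega^i$. As $i$
increases by 1, each class persists or splits in two, and the final classes are
singletons. So the classes which occur are the vertices of a tree $T$ with leaves
$1,\ldots,k$. Rank its nodes in the order in which they are split, breaking ties
arbitrarily, and give them the canonical weights.

Let $A_j$ be the set of nodes split by the basis vectors lying in $V_j$. This is a
nonempty initial segment of the ranking, so $G(A_j)=g$, and $A_m=T$. We may regard
$V_j$ as a space of vectors indexed by the leaves of $A_j$. It satisfies the
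hypothesis of Lemma \ref{decouple} for $A_j$, since for each node we may use the
vector which split it.

Form the spaces $X_o(\theta)$ and $Y_u(\theta)$ from $T$ and $V=V_j$. As $j$
varies, each of them runs through a subflag. For $u\notin A_j$, the form $\lam_u$
vanishes on $V_j$ and $Y_u(\theta)=V_j$, so such nodes make no contribution. Add
the inequalities $\Phi\ge0$ for these subflags, integrate over $\theta$, and apply
Lemma \ref{decouple} to each $A_j$. We obtain
$$
c_{m+1}w(T)\le\sum_{j=1}^m(c_j-c_{j+1})\bigl(F(A_j)-w(A_j)\bigr)
\le g(1-c_{m+1}).
$$
Since $w(T)\ge W_k$, it follows from \eqref{sandwich} that
\be\label{upper}
\beta_k\le\gamma_k\le\frac g{g+W_k}.
\ee

\section{Proof of Theorem \ref{main} lower bound}\label{sec:lower}

Call admissible weights on $T$ \emph{sufficient} if $G(A)\ge g$ for every initial
subtree $A$. Canonical weights are sufficient. More generally, suppose that the
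weights are canonical and $A\subset A'$ are initial subtrees. Then
\be\label{chain}
G(A')\ge G(A)\quad\text{if all of $A$ is ranked before all of $A'\setminus A$.}
\ee
To see this, let $v_j\in A'\setminus A$ and $C=A'\cap\{v_1,\ldots,v_j\}$. Lemma
\ref{submod} holds with equality for nested subtrees. Applying it to $C$ and
$\{v_1,\ldots,v_{j-1}\}$, and using \eqref{canonical}, we get
$G(C)\ge G(C\setminus\{v_j\})$. Adding the nodes of $A'\setminus A$ in order gives
\eqref{chain}. The case $A=\{o\}$ shows that canonical weights are sufficient.

\begin{lem}\label{construct}
If $w$ is sufficient on a tree $T$ with $k$ leaves, then
$\tilde\gamma_k\ge g/(g+w(T))$.
\end{lem}

\begin{proof}
The sufficient weights form a closed set on which $w_o\ge1$. So we may assume that
$w$ minimizes $w(T)$ on this set. Fix an order $\prec$ in which $w$ is
nondecreasing. For each initial subtree $A$, let $\eta_{A,v}$ ($v\in A$) be the
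conditional entropies of the law $\pi(A,0)$, formed with the weights $w$ and the
order $\prec$. Consider the linear program of minimizing $\sum_vw_v'$ subject to
$$
\sum_{v\in A}(\eta_{A,v}-1)w_v'\ge g\quad\text{(all $A$)},\qquad
w_v'\ge\tfrac52w_{p(v)}'\quad(v\ne o).
$$
The constraint for $A=\{o\}$ says that $w_o'\ge1$, so every feasible point is
admissible. By \eqref{greedy} and Lemma \ref{gibbs} (i), the sum over $A$ is at
most the value of $G(A)$ for the weights $w'$, with equality when $w'=w$. Thus
every feasible point is sufficient, and $w$ is feasible and optimal.

By duality there are numbers $\nu_A\ge0$ and $\tau_v\ge0$, with $\tau_o=0$, such
that $g\sum_A\nu_A=w(T)$ and
\be\label{dual}
\sum_{A\ni v}\nu_A(\eta_{A,v}-1)+\tau_v-\frac52\sum_{u\in T:\ p(u)=v}\tau_u=1
\qquad(v\in T).
\ee
Moreover, $\nu_A>0$ implies $G(A)=g$, and $\tau_v>0$ implies
$w_v=\frac52w_{p(v)}$. Two subtrees with $G=g$ must be nested, by Lemma
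\ref{submod} and sufficiency. Hence the subtrees with $\nu_A>0$ form a chain
$A_1\subset\cdots\subset A_m$. Write $\nu_j=\nu_{A_j}$ and
$\eta_{j,v}=\eta_{A_j,v}$.

We show that every $\tau_v$ is zero, working down from the root. Suppose that
$\tau_v=0$. By \eqref{dual}, there is a $j$ with $v\in A_j$ and $\eta_{j,v}>1$. By
Lemma \ref{gibbs} (ii), both children of $v$ are leaves of $A_j$. If such a child
$u$ is a node of $T$, then $G(A_j\cup\{u\})\ge g=G(A_j)$. Lemma \ref{marginal}
gives $w_u>2.67w_v$, and so $\tau_u=0$. This completes the induction, and also
shows that $A_m=T$.

Let $J_v=\{j:v\in A_j\}$. We now have
\be\label{total}
\sum_{j\in J_v}\nu_j(\eta_{j,v}-1)=1\qquad(v\in T).
\ee
By Lemma \ref{gibbs} (ii), the terms of this sum are positive until a child of $v$
enters $A_j$, and negative from then on. Therefore the sum over any nonempty
initial segment of $J_v$ is positive.

Let $V_j$ be the space of vectors in $\Q^k$ with $\lam_v=0$ for all $v\notin A_j$.
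These are the vectors constant on $B_u$ for each leaf $u$ of $A_j$. So $V_j$ is
spanned by $0$--$1$ vectors, and $V_m=\Q^k$. Let $\mu_j$ be the law of a random
$0$--$1$ vector in $V_j$ whose shape on $A_j$ has law $\pi(A_j,0)$. Put
$$
c=\frac1{1+\nu_1+\cdots+\nu_m}=\frac g{g+w(T)},\qquad
c_j=c(1+\nu_j+\cdots+\nu_m)\quad(1\le j\le m),
$$
and let $c_{m+1}$ be any number in $(0,c)$. These data form a system.

Let $V'$ be a proper subflag. Let $Q_j$ be the set of $v\in A_j$ with the following
property: if $x\in V_j'$ and $\lam_u(x)=0$ for all $u\succ v$, then $\lam_v(x)=0$.
By Gaussian elimination, $|Q_j|=\dim V_j/V_j'$. If $v\in Q_j$, then
$\lam_v(\omega)$ is determined by the coset $\omega+V_j'$ together with the
$\lam_u(\omega)$ for $u\succ v$. Expanding the mutual information of this coset
and the shape by the chain rule, we get
$H_{\mu_j}(V_j')\ge\sum_{v\in Q_j}\eta_{j,v}$. Hence
\be\label{Philower}
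\Phi(V')\ge\sum_{v\in T}\Bigl(\sum_{j:\ v\in Q_j}(c_j-c_{j+1})(\eta_{j,v}-1)
-c_{m+1}1_{v\in Q_m}\Bigr).
\ee

Since the $V_j'$ increase, $\{j:v\in Q_j\}$ is an initial segment of $J_v$. If it
is all of $J_v$, then by \eqref{total} the term for $v$ in \eqref{Philower} is
$$
c+(c-c_{m+1})(\eta_{m,v}-1)-c_{m+1}=(c-c_{m+1})\eta_{m,v}>0.
$$
If it is a shorter nonempty segment, the term is $c$ times a positive partial sum
of \eqref{total}. If it is empty, the term is zero. Some $Q_j$ is nonempty, so
$\Phi(V')>0$. Letting $c_{m+1}\to c$ completes the proof.
\end{proof}

Apply Lemma \ref{construct} to the canonical weights of a ranked tree attaining
$W_k$. With \eqref{sandwich} and \eqref{upper}, this gives $\beta_k=g/(g+W_k)$,
and \eqref{alphabeta} gives $\alpha_k=g/W_k$. Theorem \ref{main} is proved.
Comparing Lemma \ref{construct} with \eqref{upper}, we also see that
\be\label{minimal}
w(T)\ge W_k\quad\text{for all sufficient weights on a tree $T$ with $k$ leaves.}
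\ee

\section{Proof of Theorem \ref{order}}

Take a ranked tree attaining $W_{k+1}$. It has $k\ge2$ nodes, whose weights are not
all equal, so a heaviest node has weight greater than $W_{k+1}/k$. Deleting this
node leaves sufficient weights on a tree with $k$ leaves. By \eqref{minimal},
$W_k<(1-1/k)W_{k+1}$.

Next take a ranked tree attaining $W_k$. Its leaves have at least $k/2$ distinct
parents, so some leaf has a parent of weight at most $2W_k/k$. Make this leaf into
a node and rank it last. By \eqref{ratio}, $W_{k+1}\le(1+10/k)W_k$. This proves
\eqref{steps}.

For the order of magnitude, we first show that if $T$ has canonical weights and
$v\ne o$ is a node with $|B_v|=l$, then
\be\label{subtree}
w(T_v)\ge w_vW_l.
\ee
Let $P$ be the set of proper ancestors of $v$, and let $B$ be an initial subtree of
$T_v$. Let $S$ be the set of leaves of $P$ other than $v$, and put
$r=F(P,S\cup\{v\})-F(P,S)$. This lies in the permitted range for $T_v$, by Lemma
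\ref{increment}. The nodes of $B$ are heavier than those of $P$, so \eqref{rec}
gives $F(P\cup B)=F(P,S)+F_r(B)$. By \eqref{chain},
$G(P\cup B)\ge G(P\cup\{v\})$. That is,
$$
F_r(B)-w(B)\ge F_r(\{v\})-w_v.
$$
The difference $F_r(\{v\},S'')-F_0(\{v\},S'')$ is nonnegative, and vanishes unless
$S''$ contains both children of $v$. So by monotonicity,
$$
F_r(B)-F_0(B)\le F_r(\{v\})-F_0(\{v\}).
$$
Subtracting, we get $G(B)\ge G(\{v\})=gw_v$. As $G$ is homogeneous of degree 1,
the weights $w/w_v$ are sufficient on $T_v$, and \eqref{subtree} follows from
\eqref{minimal}.

Now let $k,l\ge2$, and let $T$ attain $W_{kl}$. Its $k-1$ lightest nodes form an
initial subtree $A$, and $w(A)\ge W_k$ by \eqref{minimal}. So every node outside
$A$ has weight at least $W_k/k$. Suppose that the $k$ leaves of $A$ have
$l_1,\ldots,l_k$ leaves of $T$ at or below them, so that $\sum l_i=kl$. With
$W_1=0$, \eqref{subtree} gives
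$$
W_{kl}\ge\frac{W_k}k\sum_{i=1}^kW_{l_i}.
$$
By \eqref{steps}, $W_j/(j-1)$ is increasing, and $W_j/(j-1)\gg W_l/l$ whenever
$j\ge\max(2,l/2)$. The terms with $l_i\ge l/2$ account for at least half of
$\sum(l_i-1)=k(l-1)$. Hence $W_{kl}\gg W_kW_l$, with an absolute implied constant.

In the other direction, $\beta_{kl}\ge\beta_k\beta_l$, by the product construction
of Maier and Tenenbaum (cf.\ \cite[Lemma 2.1]{FGK}). Indeed, let $c<\beta_k$,
$c'<\beta_l$ and $D_1=D^c/2$. With probability tending to 1, $\mathbf A$ has $k$
subsets with equal sums in $[D^c,D]$ and $l$ such subsets in $[D_1^{c'},D_1]$.
Their unions are $kl$ distinct sets with equal sums.

The increasing sequence $z_k=1/\beta_k=1+W_k/g$ therefore satisfies
$$
\delta z_kz_l\le z_{kl}\le z_kz_l\qquad(k,l\ge2)
$$
for an absolute constant $\delta>0$. The upper bound implies that
$\log z_k/\log k$ converges to its infimum $s$, so $z_k\ge k^s$. The lower bound
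gives $(\delta z_k)^j\le\delta z_{k^j}$ for all $j$, so $\delta z_k\le k^s$. Thus
$W_k\asymp z_k\asymp k^s$, and $\alpha_k\asymp k^{-s}$.

Finally, a tree has fewer than $2^d$ nodes of depth less than $d$. So at least half
of its $k-1$ nodes have depth at least $\log k/\log2-O(1)$, and \eqref{ratio} gives
$s\ge1+\log2.67/\log2>2.41$. By \cite[Corollary 1]{FGK},
$\liminf\log k/\log(1/\beta_k)>0.3533$, and so $s<2.84$. \qed

\begin{thebibliography}{99}

\bibitem{Ed} J. Edmonds, \emph{Submodular functions, matroids, and certain
polyhedra}, Combinatorial Structures and their Applications, Gordon and Breach,
New York, 1970, 69--87.

\bibitem{Er} P. Erd\H os, \emph{On some applications of probability to analysis
and number theory}, J. London Math. Soc. \textbf{39} (1964), 692--696.

\bibitem{EH} P. Erd\H os and R. R. Hall, \emph{The propinquity of divisors},
Bull. London Math. Soc. \textbf{11} (1979), 304--307.

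\bibitem{Smir} K. Ford, \emph{Generalized Smirnov statistics and the distribution
of prime factors}, Funct. Approx. Comment. Math. \textbf{37} (2007), 119--129.

\bibitem{Ford} K. Ford, \emph{The distribution of integers with a divisor in a
given interval}, Ann. of Math. (2) \textbf{168} (2008), 367--433.

\bibitem{FGK} K. Ford, B. Green and D. Koukoulopoulos, \emph{Equal sums in random
sets and the concentration of divisors}, Invent. Math. \textbf{232} (2023),
1027--1160.

\bibitem{HZ} J. Hou and H. Zhao, \emph{Equal subset sums and close divisors},
preprint (2026), arXiv:2609.26014.

\bibitem{MT84} H. Maier and G. Tenenbaum, \emph{On the set of divisors of an
integer}, Invent. Math. \textbf{76} (1984), 121--128.

\bibitem{MT09} H. Maier and G. Tenenbaum, \emph{On the normal concentration of
divisors, 2}, Math. Proc. Cambridge Philos. Soc. \textbf{147} (2009), 593--614.

\bibitem{MS} Y. Mao and Y. Song, \emph{Close divisors of typical integers: the
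Ford--Green--Koukoulopoulos conjecture}, preprint (2026), arXiv:2609.22296.

\bibitem{SS} A. D. Scott and A. D. Sokal, \emph{The repulsive lattice gas, the
independent-set polynomial, and the Lov\'asz local lemma}, J. Stat. Phys.
\textbf{118} (2005), 1151--1261.

\bibitem{Ten} G. Tenenbaum, \emph{Some of Erd\H os' unconventional problems in
number theory, thirty-four years later}, Erd\H os Centennial, Bolyai Soc. Math.
Stud. \textbf{25} (2013), 651--681.

\end{thebibliography}

\end{document}
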